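\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\theoremstyle{plain}
\newtheorem{thm}[defi]{Theorem}
\newtheorem{lem}[defi]{Lemma}
\newtheorem{prop}[defi]{Proposition}
\newtheorem{cor}[defi]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[defi]{Remark}
\newtheorem{nota}[defi]{Notation}
\numberwithin{equation}{section}

\newcommand{\1}{\mathbf{1}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Res}{Res}

\begin{document}

\title[Unitary forms and rationality]{Unitary forms and rationality for $C_2$-cofinite vertex operator algebras}
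\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 17B69; Secondary 81T40}

\begin{abstract}
We prove that every simple unitary $C_2$-cofinite vertex operator algebra $V$ is rational. The method is to extend the unitary form of $V$ to an arbitrary, possibly logarithmic, module by a limit of intertwining operators. The limit is shown to be non-degenerate by exchanging the two cycles of a torus.
\end{abstract}
\maketitle

\section{Introduction}
The representation theory of $C_2$-cofinite vertex operator algebras (VOAs) is well developed. Their modules form a finite braided tensor category \cite{H09,HLZ}, and their pseudo-trace functions are modular invariant \cite{Mi,H24}. Such a VOA need not be rational, as the triplet algebras show \cite{AM}. It has long been expected that this cannot happen for a unitary VOA. The usual reason given is that a self-adjoint operator $L_0$ has no Jordan blocks. However, unitarity is a condition on the VOA alone, and it is not inherited by modules in general: the Heisenberg VOA is unitary and has logarithmic modules. In this article, we prove that every simple unitary $C_2$-cofinite VOA is rational, and that all of its modules are unitary (Theorem \ref{main}).

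Earlier results in this direction need further hypotheses. McRae \cite{Mc} proved that a simple self-dual $\mathbb{N}$-graded $C_2$-cofinite VOA is rational if its Zhu algebra is semisimple. Dong, Jiao and Xu \cite[Theorem 3.1]{DJX} gave a criterion for a simple unitary VOA whose conformal vector is a positive combination of conformal vectors of regular subalgebras, under a positivity assumption on the modules of those subalgebras. When rationality is assumed as well as $C_2$-cofiniteness, the unitarity of all modules was recently established in \cite{OAI}. Our proof of Theorem \ref{main} uses none of these three results.

Our argument has a loose parallel in Lam's proof \cite{La} of unitarity for the holomorphic VOAs of central charge $24$ with $V_1\neq0$. There a unitary form on a fixed point subalgebra is extended by means of anti-linear maps from the other eigenspaces to their contragredient modules. The key point is that two commuting automorphisms are exchanged by a third symmetry. Information available for one of them is thereby transported to the other.

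Our proof also has two steps, although a general module has no useful automorphisms. First, we pair a module $M$ with $M'$ to obtain linear functionals on $V$, and we let the insertion point approach the unit circle. The norms of these functionals control the conformal weights, and their limits give anti-linear maps $M\to M'$. Second, we must show that the limits are not zero. The analogues of the two commuting automorphisms are the translations along the two cycles of a torus, and the exchanging symmetry is $\tau\mapsto-1/\tau$. It carries the unknown translation to one which can be computed on the vacuum.

The use of two-point functions on a torus to show that a fusing coefficient is non-zero is due to Moore and Seiberg \cite{MS} and Huang \cite{H08}; McRae \cite{Mc} adapted it to the non-semisimple setting. Deriving positivity from four-point functions goes back to Wassermann \cite{Wa} and was developed for VOAs by Gui \cite{Gui}.

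The article is arranged in the following way. Section 2 collects the definitions and the known results on $C_2$-cofinite VOAs. In Section 3, we show that all conformal weights are non-negative and we determine the action of $V$ in weight zero. In Section 4, we study trace functions and prove the non-vanishing statement. In Section 5, we construct the unitary form on a module and deduce the main theorem.

\section{Unitary VOA and conjugate modules}

We begin with the definition of unitarity.

\begin{defi}[\cite{DL}]
Let $\phi$ be an anti-linear involution of a VOA $V$. A sesquilinear form $(\ ,\ )$ on a $V$-module $M$, linear in the first variable, is \emph{invariant} if
\[
(Y(e^{zL_1}(-z^{-2})^{L_0}a,z^{-1})x_1,x_2)=(x_1,Y(\phi(a),z)x_2)
\]
for $a\in V$ and $x_1,x_2\in M$. The module is \emph{unitary} if it has a positive definite invariant Hermitian form. The VOA is \emph{unitary} if it is a unitary module over itself.
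\end{defi}

\begin{rmk}
A simple unitary VOA is self-dual and of CFT-type \cite[Proposition 5.3]{CKLW}. We identify $V$ with $V'$ by the invariant bilinear form with $\la\1,\1\ra=1$, and we normalize the Hermitian form so that $(u,v)=\la u,\phi(v)\ra$.
\end{rmk}

From now on, $V$ is a simple unitary $C_2$-cofinite VOA of central charge $c$. A \emph{module} is a grading-restricted generalized $V$-module. Thus $M=\bigoplus_\lambda M_{[\lambda]}$ is the sum of finite dimensional generalized eigenspaces of $L_0$, and $L_0$ may have Jordan blocks. We write $\pi_\lambda$ for the projection to $M_{[\lambda]}$ and $M'$ for the contragredient module. For $v\in V_k$ we put $o(v)=v_{k-1}$. Intertwining operators may be logarithmic, and $\log z$ is real when $z>0$.

The next two theorems hold for every $C_2$-cofinite VOA of CFT-type.

\begin{thm}[\cite{ABD,Mi,H09}]\label{finite}
The Zhu algebra $A(V)$ is finite dimensional. Every finitely generated weak $V$-module is a module in the above sense. Every module $M$ has finite length and rational weights, and $M/C_2(M)$ is finite dimensional. There are finitely many irreducible modules $M_j$, and each has a projective cover $P_j$.
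\end{thm}

\begin{thm}[\cite{H09,HLZ}]\label{assoc}
Let $\Y_a$ and $\Y_b$ be intertwining operators of types $\binom{N_1}{A\,N_2}$ and $\binom{N_2}{B\,N_3}$. The matrix coefficients of $\Y_a(x,z_1)\Y_b(x',z_2)$ converge absolutely for $|z_1|>|z_2|>0$. There are a module $X$ and intertwining operators $\Y_1,\Y_2$ of types $\binom{N_1}{X\,N_3}$ and $\binom{X}{A\,B}$ such that
\[
\la y,\Y_a(x,z_1)\Y_b(x',z_2)y'\ra=\la y,\Y_1(\Y_2(x,z_1-z_2)x',z_2)y'\ra
\]
for $z_1>z_2>z_1-z_2>0$. The right side converges absolutely as a series in powers of $z_1-z_2$ and $\log(z_1-z_2)$.
\end{thm}

We call $(\Y_1,\Y_2)$ an \emph{iterate} for the product $\Y_a\Y_b$.

\subsection{Conjugate modules}
For a module $M$, let $\overline M=\{\bar x\mid x\in M\}$ be the complex conjugate space, with the action $\phi(a)_n\bar x=\overline{a_nx}$. It is again a module. We identify $\overline{M'}$ with $(\overline M)'$ by $\la\bar y,\bar x\ra=\overline{\la y,x\ra}$.

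\begin{lem}[cf.\ {\cite[Section 2]{La}}]\label{form}
If $f\in\Hom_V(\overline M,M')$, then $(x_1,x_2)=\la f(\bar x_2),x_1\ra$ is an invariant sesquilinear form on $M$. A unitary module is completely reducible.
\end{lem}

\begin{proof}
The first claim is the definition of the action on $M'$. In a unitary module the weight spaces are mutually orthogonal and finite dimensional, so the orthogonal complement of a submodule is a complementary submodule.
\end{proof}

\section{Intertwining operators and conformal weights}

For a module $M$, define intertwining operators $\Y_M$ of type $\binom{M}{M\,V}$ and $\Y^M$ of type $\binom{V}{M\,M'}$ by
\begin{align*}
\Y_M(x,z)v&=e^{zL_{-1}}Y(v,-z)x,\\
\la v,\Y^M(x,z)y\ra&=\la y,\Y_M(e^{zL_1}e^{\pi iL_0}z^{-2L_0}x,z^{-1})v\ra .
\end{align*}
Thus $\Y^M$ is the adjoint of $\Y_M$ \cite[Part II]{HLZ}. We put $g=e^{L_1}e^{\pi iL_0}$. This operator is bijective on every module, since $L_1$ is locally nilpotent.

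\begin{lem}\label{basic}
Let $x\in M$, $y\in M'$ and $v\in V$.
\begin{enumerate}[{\rm (1)}]
\item $\la y,\Y_M(x,z)v\ra=\la v,\Y^M(e^{zL_1}e^{-\pi iL_0}z^{-2L_0}x,z^{-1})y\ra$.
\item $\la\1,\Y^M(x,1)y\ra=\la e^{L_1}y,gx\ra$. If $x\neq0$, this is non-zero for some homogeneous $y$.
\item $(Y,\Y^M)$ is an iterate for the product $\Y^M\Y_{M'}$.
\item Every intertwining operator of type $\binom{V}{M\,N}$ has the form $\Y^M(\cdot,z)f(\cdot)$ with $f\in\Hom_V(N,M')$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) follows from $t^{L_0}L_1t^{-L_0}=t^{-1}L_1$, and (2) from $\Y_M(x,z)\1=e^{zL_{-1}}x$. For (3), the product and the iterate both send $\1$ to $e^{z_2L_{-1}}\Y^M(x,z_1-z_2)y$. They have the same commutation relations with the modes of $V$, so they agree on $V$. For (4), the inverse adjoint has type $\binom{N'}{M\,V}$. Evaluation on $\1$ shows that it is $\Y_{N'}(f'(\cdot),z)$ for some $f'\in\Hom_V(M,N')$. Take for $f$ the transpose of $f'$.
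\end{proof}

\subsection{Functionals on $V$}
For linear functionals $\alpha,\beta$ on $V$, set
\[
[\alpha,\beta]=\sum_{k\ge0}\sum_{v}\alpha(v)\beta(\phi(v)),\qquad \|\alpha\|^2=\sum_{k\ge0}\sum_v|\alpha(v)|^2,
\]
where $v$ runs over an orthonormal basis of $V_k$. The vectors $\phi(v)$ form the dual basis for $\la\ ,\ \ra$, and they are also orthonormal. Hence
\begin{equation}\label{CS}
|[\alpha,\beta]|\le\|\alpha\|\,\|\beta\|.
\end{equation}

\begin{nota}
For $0<\ep<1$ put $r=(1+\ep)^{1/2}$. For $x\in M$ and $y\in M'$, define a functional on $V$ by
\[
\alpha_\ep(x,y)(v)=\la y,\Y_M(\ep^{L_0}x,r)v\ra .
\]
\end{nota}

Since $r$ and $\ep$ are real, $\alpha_\ep(\bar x,\bar y)(\phi(v))=\overline{\alpha_\ep(x,y)(v)}$. Therefore
\begin{equation}\label{norm}
\|\alpha_\ep(x,y)\|^2=[\alpha_\ep(x,y),\alpha_\ep(\bar x,\bar y)].
\end{equation}

Let $h_0$ be the smallest weight which occurs in any module. Then $h_0\le0$, because $V$ is a module. Each space $M_{[h_0]}$ is killed by the modes which lower the weight, so it is an $A(V)$-module. As $A(V)$ is finite dimensional, there is a largest integer $K\geq0$ such that $(L_0-h_0)^K$ is non-zero on $M_{[h_0]}$ for some module $M$.

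\begin{lem}\label{cluster}
Let $A,B$ be modules and let $x\in A$, $y\in A'$, $x'\in B$, $y'\in B'$. The series $[\alpha_\ep(x,y),\alpha_\ep(x',y')]$ converges, and it is $O(\ep^{h_0}|\log\ep|^K)$ as $\ep\to0$. If $h_0=K=0$, it tends to
\[
\la y,\Y_1\bigl(\pi_0\Y_2(x,1)e^{-\pi iL_0}x',1\bigr)y'\ra ,
\]
where $(\Y_1,\Y_2)$ is an iterate for $\Y_A\Y^B$.
\end{lem}

\begin{proof}
By Lemma \ref{basic} (1), the series is
\[
\la y,\Y_A(\ep^{L_0}x,r)\Y^B(e^{rL_1}e^{-\pi iL_0}r^{-2L_0}\ep^{L_0}x',r^{-1})y'\ra ,
\]
which converges since $r>1$. Conjugate by $r^{L_0}$ and use $e^{rL_1}\ep^{L_0}=\ep^{L_0}e^{\ep rL_1}$. The series becomes
\begin{equation}\label{scaled}
\la y_\ep,\Y_A(\ep^{L_0}x_\ep,1+\ep)\Y^B(\ep^{L_0}x'_\ep,1)y'_\ep\ra ,
\end{equation}
where
\[
x_\ep=r^{L_0}x,\quad x'_\ep=r^{L_0}e^{\ep rL_1}e^{-\pi iL_0}r^{-2L_0}x',\quad y_\ep=r^{-L_0}y,\quad y'_\ep=r^{L_0}y'.
\]
These four vectors stay in fixed finite dimensional spaces, and they tend to $x$, $e^{-\pi iL_0}x'$, $y$ and $y'$. By multilinearity it suffices to study \eqref{scaled} with four fixed vectors $x,x',y,y'$.

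We have $\Y_2(\ep^{L_0}x,\ep)\ep^{L_0}=\ep^{L_0}\Y_2(x,1)$. So by Theorem \ref{assoc} the expression equals
\[
\sum_\lambda\la y,\Y_1\bigl(\ep^{L_0}\pi_\lambda\Y_2(x,1)x',1\bigr)y'\ra ,
\]
where $\lambda$ runs over the weights of a module $X$. This is an absolutely convergent series in the monomials $\ep^\lambda(\log\ep)^k$. Here $\lambda\ge h_0$ lies in a discrete set, $k$ is bounded, and $k\le K$ when $\lambda=h_0$. Both claims follow.
\end{proof}

\subsection{Vectors of weight zero}

\begin{prop}\label{weights}
We have $h_0=K=0$. That is, all weights are non-negative, and $L_0=0$ on $M_{[0]}$ for every module $M$.
\end{prop}

\begin{proof}
Choose $M$, $x\in M_{[h_0]}$ and $y\in M'_{[h_0]}$ with $\la y,(L_0-h_0)^Kx\ra\neq0$. Then $\alpha_\ep(x,y)(\1)=\la y,\ep^{L_0}x\ra$ is asymptotic to a non-zero multiple of $\ep^{h_0}(\log\ep)^K$. Since $|\alpha_\ep(x,y)(\1)|\le\|\alpha_\ep(x,y)\|$, equation \eqref{norm} and Lemma \ref{cluster} give
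\[
\ep^{2h_0}|\log\ep|^{2K}=O(\ep^{h_0}|\log\ep|^{K}).
\]
As $h_0\le0$, this forces $h_0=K=0$.
\end{proof}

In particular, $\|\alpha_\ep(x,y)\|$ has a finite limit for all $x\in M$ and $y\in M'$.

\begin{prop}\label{zero}
For every module $M$ and $v\in V$, the operator $o(v)$ acts on $M_{[0]}$ as the scalar $\la\1,v\ra$.
\end{prop}

\begin{proof}
Let $x\in M_{[0]}$ and $y\in M'_{[0]}$. For $v\in V_k$ we have $\alpha_\ep(x,y)(v)=(-r)^{-k}\la y,o(v)x\ra$. Let $a\in V_k$ be a unit vector with $k\ge1$ and $L_1a=0$. With $(k)_n=k(k+1)\cdots(k+n-1)$, we have
\[
o(L_{-1}^na)=(-1)^n(k)_n\,o(a),\qquad\|L_{-1}^na\|^2=n!\,(2k)_n .
\]
Hence
\[
\|\alpha_\ep(x,y)\|^2\ge|\la y,o(a)x\ra|^2\sum_{n\ge0}\frac{(k)_n^2}{n!\,(2k)_n}\,r^{-2k-2n}.
\]
The fraction is asymptotic to a positive multiple of $1/n$, so the sum is unbounded as $\ep\to0$. The left side is bounded, and thus $o(a)=0$ on $M_{[0]}$. By unitarity, the vectors $L_{-1}^na$ span $\bigoplus_{k\ge1}V_k$.
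\end{proof}

\section{Trace functions}

Put $q_z=e^{2\pi iz}$ and $q=q_\tau$. Let $\U$ be the operator attached to the change of coordinate $z\mapsto q_z-1$ in \cite[Section 1]{H05}. It has the form $(2\pi i)^{L_0}\exp(\sum_{n>0}b_nL_n)$. With $\U(t)=t^{L_0}\U$, every intertwining operator satisfies
\begin{equation}\label{coord}
\U\,\Y(x,z)=\Y(\U(q_z)x,q_z-1)\,\U .
\end{equation}
For $v\in V_k$, set
\[
Z(v,\tau)=\tr_Vo(\U v)q^{L_0-c/24},\qquad Z^S(v,\tau)=\tau^{-k}Z(v,-1/\tau),
\]
and extend linearly. Let $\chi_M(\tau)=\tr_Mq^{L_0-c/24}$.

\subsection{One-point functions}
Let $E$ be a finite dimensional algebra with a symmetric linear function. It determines a pseudo-trace $\tr^E$ on the endomorphisms of any finitely generated projective right $E$-module. We only use that $\tr^E$ is linear, invariant under isomorphisms and additive on direct sums.

\begin{thm}[\cite{Zhu,Mi}; see also \cite{H24}]\label{modular}
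\leavevmode
\begin{enumerate}[{\rm (1)}]
\item If $f$ is an elliptic function for $\Z+\Z\tau$ with poles only at lattice points, then $Z(\Res_wf(w)Y(a,w)v,\tau)=0$ for all $a,v\in V$.
\item There are an algebra $E$ as above and a module $W$, on which $E$ acts by module endomorphisms and which is projective over $E$, such that
\[
Z^S(v,\tau)=\sum_\lambda\tr^E_{W_{[\lambda]}}o(\U v)q^{L_0-c/24}.
\]
The series converges absolutely on the upper half plane.
\end{enumerate}
\end{thm}

\begin{prop}\label{limit}
For every $v\in V$,
\[
\lim_{T\to\infty}\frac{Z^S(v,iT)}{Z^S(\1,iT)}=\la\1,\U v\ra .
\]
\end{prop}

\begin{proof}
Let $\ell$ be the pseudo-trace of the identity on $W_{[0]}$. By Propositions \ref{weights} and \ref{zero},
\[
e^{-2\pi cT/24}Z^S(v,iT)\longrightarrow\ell\,\la\1,\U v\ra .
\]
It remains to show that $\ell\neq0$.

The functor $W\mapsto W_{[\lambda]}$ is exact, so it is represented by a projective module. Thus $W_{[\lambda]}\cong\bigoplus_j\Hom_V(P_j,W)\otimes(M_j)_{[\lambda]}$, naturally in $W$. The nilpotent part of $L_0$ is a module endomorphism of $W$. It follows that
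\begin{equation}\label{poly}
Z^S(\1,\tau)=\sum_jp_j(\tau)\chi_{M_j}(\tau)
\end{equation}
for some polynomials $p_j$, as observed in \cite{Mi}.

For Li's decreasing filtration, $\mathrm{gr}\,M_j$ is generated by $M_j/C_2(M_j)$ over the commutative algebra $\mathrm{gr}\,V$ \cite{Li05}. The action is additive in the weights, and $M_j/C_2(M_j)$ is finite dimensional. Hence $\chi_{M_j}(it)\le\dim(M_j/C_2(M_j))\,\chi_V(it)$ for $t>0$. Evaluating \eqref{poly} at $\tau=i/T$, we obtain a constant $C>0$ such that, for $T\ge1$,
\[
e^{2\pi cT/24}\le\chi_V(iT)=Z^S(\1,i/T)\le C\chi_V(i/T)=CZ^S(\1,iT).
\]
Therefore $\ell\ge1/C$.
\end{proof}

\subsection{Two-point functions}
We need the genus one version of Theorem \ref{assoc}, for ordinary traces only.

\begin{thm}[\cite{H05,Fi}; see {\cite[Section 2]{H24}}]\label{genusone}
In the situation of Theorem \ref{assoc}, assume that $N_1=N_3=N$. The trace
\[
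\tr_N\Y_a(\U(q_{z_1})x,q_{z_1})\,\Y_b(\U(q_{z_2})x',q_{z_2})\,q^{L_0-c/24}
\]
converges absolutely for $0<\mathrm{Im}(z_2-z_1)<\mathrm{Im}\,\tau$ and is holomorphic there. When $|z_1-z_2|$ is small, it equals the absolutely convergent series
\[
\sum_\lambda\tr_N\Y_1\bigl(\U\pi_\lambda\Y_2(x,z_1-z_2)x',1\bigr)q^{L_0-c/24}.
\]
\end{thm}

In the rest of this section, $M$ is a module on which $L_0$ is semisimple. For $x\in M$ and $y\in M'$, define the series
\[
F_{x,y}(z)=Z(\Y^M(x,z)y,\tau).
\]
Let $\wp$ be the Weierstrass function and $G_{2n}$ the Eisenstein series of $\Z+\Z\tau$. Grade the ring $R=\C[G_4,G_6,\wp,\wp']$ by giving its generators the degrees $4,6,2,3$. The next lemma is due to Huang \cite{H05}; we recall the argument.

\begin{lem}\label{ode}
For homogeneous $x$ and $y$, there are $n\geq1$ and elements $r_k\in R$ of degree $k$ such that, for all $\tau$,
\[
F_{x,y}^{(n)}+r_1(z;\tau)F_{x,y}^{(n-1)}+\dots+r_n(z;\tau)F_{x,y}=0 .
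\]
\end{lem}

\begin{proof}
Apply Theorem \ref{modular} (1) to the Taylor coefficients in $z$ of $\wp(w-z)$. The Jacobi identity gives, for all $a,x,y$,
\[
F_{a_{-2}x,y}=-\sum_{k\ge1}(2k+1)G_{2k+2}F_{a_{2k}x,y}-\sum_{k\ge0}\frac{\wp^{(k)}(-z)}{k!}F_{x,a_ky}.
\]
The function $\wp(w)$ gives a similar formula for $F_{x,a_{-2}y}$. These relations are homogeneous, and the vectors on their right sides have smaller total weight. Since $M/C_2(M)$ and $M'/C_2(M')$ are finite dimensional, the quotient of $R\otimes M\otimes M'$ by the relations is a finitely generated graded $R$-module. As $R$ is noetherian, some $L_{-1}^nx\otimes y$ is a homogeneous $R$-linear combination of the $L_{-1}^kx\otimes y$ with $k<n$. Finally, $F_{L_{-1}x,y}=F'_{x,y}$.
\end{proof}

We now exchange the two cycles.

\begin{prop}\label{nonzero}
Let $x\in M$ and $y\in M'$ be homogeneous vectors with $\la\1,\Y^M(x,1)y\ra\neq0$. Let $(\Y_1,\Y_2)$ be an iterate for $\Y_{M'}\Y^M$, and put $w=\pi_0\Y_2(y,1)x$. Then $\Y_1(w,1)\neq0$.
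\end{prop}

\begin{proof}
Let $d=\wt x+\wt y$ and write $\Y^M(x,z)y=\sum_{k\ge0}u_kz^{k-d}$ with $u_k\in V_k$. Take $\tau=i/T$ with $T\ge2$. We continue $F=F_{x,y}$ along the segment from $0$ to $-\tau$ and compute its singularity at $-\tau$ in two ways.

\medskip
\noindent\textbf{Step 1: the expansion at $-\tau$.}
By Lemma \ref{basic} (3) and Theorem \ref{genusone}, on the open segment we have
\begin{align*}
F(z)&=\tr_V\Y^M(\U(q_z)x,q_z)\,\Y_{M'}(\U y,1)\,q^{L_0-c/24}\\
&=\tr_{M'}\Y_{M'}(\U y,1)\,\Y^M(\U(q_{z+\tau})x,q_{z+\tau})\,q^{L_0-c/24}.
\end{align*}
The second equality is the cyclicity of the trace. Put $s=-(z+\tau)$. For small $s$, Theorem \ref{genusone} gives
\begin{equation}\label{expansion}
F(z)=s^{-d}\sum_\lambda\tr_{M'}\Y_1\bigl(\U s^{L_0}\pi_\lambda\Y_2(y,1)x,1\bigr)q^{L_0-c/24}.
\end{equation}
Here $\lambda$ runs over the weights of a module $X$ which does not depend on $T$. By Proposition \ref{weights} we have $\lambda\ge0$ and $\U s^{L_0}w=w$. So the term with $\lambda=0$ in the sum is the constant $\tr_{M'}\Y_1(w,1)q^{L_0-c/24}$.

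\medskip
\noindent\textbf{Step 2: the limit $T\to\infty$.}
Define
\[
H_T(\zeta)=\sum_{k\ge0}\frac{Z^S(u_k,iT)}{Z^S(\1,iT)}\,\zeta^{k-d}.
\]
This is a non-zero constant multiple of $F(-\tau\zeta)$, and $z=-\tau$ corresponds to $\zeta=1$. Since $r_k$ has degree $k$, the function $H_T$ satisfies the equation of Lemma \ref{ode} with the coefficients $r_k(\zeta;iT)$.

As $T\to\infty$, these coefficients converge locally uniformly on $\C\setminus\Z$. The functions $\zeta^kr_k(\zeta;iT)$ are holomorphic on $|\zeta|<1$ and converge locally uniformly there. Their values at $0$ do not depend on $T$. Hence $0$ is a regular singular point with a fixed indicial polynomial.

By Proposition \ref{limit}, each coefficient of $H_T$ converges. Beyond the roots of the indicial polynomial, the Frobenius recursion bounds these coefficients by a geometric sequence which is independent of $T$. Thus $\zeta^dH_T$ converges uniformly near $0$. By continuous dependence of solutions on the equation, $H_T$ then converges locally uniformly along every path in $\C\setminus\Z$. By \eqref{coord}, the limit is
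\[
H_\infty(\zeta)=\la\1,\U\,\Y^M(x,\zeta)y\ra=\la\1,\Y^M(\U(q_\zeta)x,q_\zeta-1)\U y\ra .
\]
This is a finite sum
\[
H_\infty(\zeta)=\sum_{j,k\ge0}c_{jk}\,q_\zeta^{\wt x-j}(q_\zeta-1)^{j+k-d},
\]
where $c_{00}$ is a non-zero multiple of $\la\1,\Y^M(x,1)y\ra$. Therefore the continuation of $(1-\zeta)^dH_\infty$ along $(0,1)$ is holomorphic and non-zero at $\zeta=1$.

\medskip
\noindent\textbf{Step 3: comparison.}
By \eqref{expansion}, $f_T=(1-\zeta)^dH_T$ is a series in the monomials $(1-\zeta)^\lambda\log^k(1-\zeta)$. The exponents $\lambda$ lie in finitely many classes modulo $\Z$ and $k$ is bounded, both independently of $T$. The constant term of $f_T$ is a multiple of $\tr_{M'}\Y_1(w,1)q^{L_0-c/24}$.

Let $\mu$ be the monodromy around $\zeta=1$. There are finitely many polynomials $\rho_m$, independent of $T$, such that
\[
\sum_m\rho_m(\log(1-\zeta))\,\mu^mf
\]
is the part with $\lambda\in\Z$ and $k=0$ of any series $f$ of this shape. Indeed, a polynomial in $\mu$ projects to the part with $\lambda\in\Z$. On that part $\mu$ is unipotent, and $\exp(-\log(1-\zeta)\log\mu/2\pi i)$ removes the logarithms.

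The constant term of $f_T$ is the mean of this single-valued function over the circle $|1-\zeta|=1/2$. By Step 2, it converges to the value of $(1-\zeta)^dH_\infty$ at $1$, which is not zero. Hence $\tr_{M'}\Y_1(w,1)q^{L_0-c/24}\neq0$ for large $T$.
\end{proof}

\section{Unitary form on modules}

Let $M$ be a module and $m\in M'$. For $x_1,x_2\in M$, define
\[
Q_m(x_1,x_2)=\lim_{\ep\to0}\,[\alpha_\ep(x_1,m),\alpha_\ep(\bar x_2,\bar m)].
\]
The limit exists by Lemma \ref{cluster} and Proposition \ref{weights}. By \eqref{norm}, $Q_m$ is a positive semi-definite Hermitian form with $Q_m(x,x)=\lim\|\alpha_\ep(x,m)\|^2$.

\begin{lem}\label{positive}
Assume that $L_0$ is semisimple on $M$, and let $x\in M$ be homogeneous and non-zero. Then $Q_m(x,x)>0$ for some homogeneous $m\in M'$.
\end{lem}

\begin{proof}
Choose a homogeneous $y$ as in Lemma \ref{basic} (2). By Proposition \ref{nonzero}, there are homogeneous $m\in M'$ and $m'\in M$ with $\la m',\Y_1(w,1)m\ra\neq0$. Apply Lemma \ref{cluster} with $A=M'$ and $B=M$. It gives
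\[
\lim_{\ep\to0}\,[\alpha_\ep(y,m'),\alpha_\ep(x,m)]=e^{-\pi i\wt x}\la m',\Y_1(w,1)m\ra\neq0 .
\]
Since $\|\alpha_\ep(y,m')\|$ is bounded, \eqref{CS} shows that $\|\alpha_\ep(x,m)\|$ does not tend to $0$.
\end{proof}

\subsection{Invariance of the form}

\begin{lem}\label{vacuum}
For every module $M$, we have $L_{-1}M_{[0]}=0$.
\end{lem}

\begin{proof}
Let $x\in M_{[0]}$. Since $L_0x=0$, the operator $L_0$ is semisimple on the submodule generated by $x$. We may replace $M$ by this submodule. Let $m\in M'$ have weight $\lambda$, and let $a_k$ be the squared norm of the functional $v\mapsto\la m,\Y_M(x,1)v\ra$ on $V_k$. For $v\in V_k$,
\[
\la m,\Y_M(x,z)v\ra=z^{\lambda-k}\la m,\Y_M(x,1)v\ra .
\]
Hence $\|\alpha_\ep(x,m)\|^2=\sum_ka_k(1+\ep)^{\lambda-k}$. This is bounded as $\ep\to0$, so $\sum_ka_k<\infty$. By the $L_{-1}$-derivative property,
\[
\|\alpha_\ep(L_{-1}x,m)\|^2=\sum_ka_k\,\ep^2(\lambda-k)^2(1+\ep)^{\lambda-k-1}.
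\]
The factor which multiplies $a_k$ is bounded uniformly in $k$ and $\ep$, and it tends to $0$ for each $k$. By dominated convergence, $Q_m(L_{-1}x,L_{-1}x)=0$ for every homogeneous $m$. Lemma \ref{positive} now gives $L_{-1}x=0$.
\end{proof}

\begin{prop}\label{invariant}
For each $m\in M'$, there is $f_m\in\Hom_V(\overline M,M')$ such that
\[
Q_m(x_1,x_2)=\la f_m(\overline{gx_2}),gx_1\ra .
\]
Consequently, $(x_1,x_2)_m=\la f_m(\bar x_2),x_1\ra$ is a positive semi-definite invariant Hermitian form on $M$.
\end{prop}

\begin{proof}
Let $(\Y_1,\Y_2)$ be an iterate for $\Y_M\Y^{\overline M}$, with intermediate module $X$. Choose a basis $\{w_j\}$ of $X_{[0]}$ and let $\{w_j'\}$ be the dual basis of $X'_{[0]}$. By Lemma \ref{vacuum} we have $L_{-1}w'_j=0$, so $a\mapsto a_{-1}w'_j$ is a module map $V\to X'$ \cite{Li94}. Let $p_j\colon X\to V$ be its transpose. Then $\pi_0u=\sum_j\la\1,p_ju\ra w_j$ for $u\in X$. By Lemma \ref{cluster},
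\[
Q_m(x_1,x_2)=\la\1,\Y(x_1,1)e^{-\pi iL_0}\bar x_2\ra,\qquad \Y=\sum_j\la m,\Y_1(w_j,1)\bar m\ra\,p_j\Y_2 .
\]
Now $\Y$ is an intertwining operator of type $\binom{V}{M\,\overline M}$. By Lemma \ref{basic} (4), it equals $\Y^M(\cdot,z)f_m(\cdot)$ for some $f_m\in\Hom_V(\overline M,M')$. Since $e^{L_1}e^{-\pi iL_0}\bar x_2=\overline{gx_2}$, the formula follows from Lemma \ref{basic} (2). The last claim follows from Lemma \ref{form} and the bijectivity of $g$.
\end{proof}

\begin{prop}\label{unitary}
Every module is unitary.
\end{prop}

\begin{proof}
The radical of each form $(\ ,\ )_m$ is a submodule of $M$. Suppose that the intersection of all these radicals contains an irreducible submodule $N$. Then $L_0$ is semisimple on $N$, and $gN=N$. Hence $Q_m(x,x)=0$ for all $x\in N$ and $m\in M'$.

For $x\in N$, the functional $\alpha_\ep(x,m)$ depends only on the restriction of $m$ to $N$. The restriction map $M'\to N'$ is surjective, so this contradicts Lemma \ref{positive} for $N$. Thus the intersection of the radicals is zero. Since $M$ has finite length, finitely many of the radicals already have zero intersection. The sum of the corresponding forms is positive definite and invariant.
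\end{proof}

\subsection{Rationality}
Recall that a VOA is \emph{regular} if every weak module is a direct sum of irreducible ordinary modules. A regular VOA is rational. We can now state the main theorem.

\begin{thm}\label{main}
Every simple unitary $C_2$-cofinite vertex operator algebra is regular, and in particular rational. All of its grading-restricted generalized modules are unitary.
\end{thm}

\begin{proof}
The second statement is Proposition \ref{unitary}. A weak module is the sum of its finitely generated submodules. By Theorem \ref{finite}, Proposition \ref{unitary} and Lemma \ref{form}, each of these is a direct sum of irreducible ordinary modules. Hence so is the whole weak module.
\end{proof}

Since regular VOAs are $C_2$-cofinite \cite{Li99}, a simple unitary VOA is regular if and only if it is $C_2$-cofinite. Theorem \ref{main} also removes the rationality hypothesis from the results of \cite{OAI} and \cite{CGGH}.

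\begin{cor}
Let $V$ be a simple unitary $C_2$-cofinite VOA. Then $V$ generates a completely rational conformal net. Every simple conformal extension of $V$ of CFT-type is unitary and regular.
\end{cor}

\begin{proof}
By Theorem \ref{main}, $V$ is strongly rational. According to the preprint \cite{OAI}, a simple unitary strongly rational VOA generates a completely rational net and is completely unitary, that is, its modules are unitary and its fusion forms are positive. By \cite[Section 4]{CGGH}, a simple extension of CFT-type of a completely unitary VOA is again completely unitary, and in particular unitary and regular.
\end{proof}

\end{document}
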